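\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}

\title{Geodesic flows of Finsler metrics of constant positive\\
flag curvature in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the geodesic flow of a closed Finsler manifold of flag
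curvature~$1$, in any dimension, is conjugate to that of a Katok metric on a
spherical space form. The conjugacy preserves the contact forms. On~$S^n$, the
lengths less than $2\pi$ of closed geodesics, with multiplicities, classify
these flows. We also show that the metrics themselves correspond to an open set
of totally real spheres in the affine quadric.

The main step is the equality case of Shokurov's bound for isolated Fano cones:
such a cone is smooth if its minimal log discrepancy equals its dimension.
\end{abstract}

\section{Introduction}

A closed Finsler manifold of constant nonpositive flag curvature is Riemannian
or locally Minkowskian~\cite{AZ}. Constant positive flag curvature is far less
rigid. The basic examples are the \textit{Katok metrics}~\cite{Katok,Ziller}.
For $B\in\mathfrak{so}(n{+}1)$ of operator norm $\|B\|<1$, the Katok metric
$F_B$ on $S^n\subset\R^{n+1}$ is defined by its dual norm
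$$
F_B^*(x,y)=|y|+\langle y,Bx\rangle,\qquad y\perp x .
$$
It has flag curvature~$1$, see~\cite{BRS}, and it descends to $S^n/\Gamma$ if
$\Gamma\subset\mathrm{O}(n{+}1)$ is finite, acts freely and commutes with~$B$.
Examples of a different kind were found by Bryant~\cite{Bryant}.

Bryant, Foulon, Ivanov, Matveev and Ziller~\cite{BFIMZ} proved that on $S^2$
and $\mathbb{RP}^2$ the geodesic flow of any metric of flag curvature~$1$ is
smoothly conjugate to that of a Katok metric. Their proof uses the
classification of circle and torus actions on $3$-manifolds. In higher
dimensions they obtained integrability and vanishing of the entropy, and
Xu~\cite{Xu} later estimated the number of closed geodesics in terms of the
isometry group. We prove the conjugacy theorem with no restriction on the
dimension or the topology.

\begin{theorem}\label{main}
Let $(M,F)$ be a closed connected Finsler manifold of dimension $n\ge2$ and
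flag curvature~$1$. Then there are a Katok metric on a spherical space form
$S^n/\Gamma$, with $\Gamma\cong\pi_1(M)$, and a diffeomorphism of unit tangent
bundles $\mathrm{U}(M)\to\mathrm{U}(S^n/\Gamma)$ that preserves the Hilbert
contact forms, and hence conjugates the geodesic flows.

If $M$ is simply connected, this diffeomorphism can be chosen equivariant with
respect to a faithful representation $\Isom(F)\to\mathrm{O}(n{+}1)$.
\end{theorem}

It follows that, on $S^n$, the unit vectors tangent to closed geodesics of a
given length $T<2\pi$ form a sphere of odd dimension $2m-1$, if there are any.
We call $m$ the \textit{multiplicity} of~$T$.

\begin{theorem}\label{invariant}
For two Finsler metrics of flag curvature~$1$ on $S^n$, the following are
equivalent:
\begin{enumerate}
\item[(a)] Their geodesic flows are conjugate by a homeomorphism.
\item[(b)] Their geodesic flows are conjugate by a diffeomorphism that preserves
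the Hilbert forms.
\item[(c)] They have the same lengths less than $2\pi$ of closed geodesics, with
the same multiplicities.
\end{enumerate}
The lists of lengths that occur in (c) are exactly the multisets in
$(\pi,2\pi)$ with at most $\lfloor\frac{n+1}2\rfloor$ elements.
\end{theorem}

For $n=2$ the list has at most one element, and one recovers the main theorem
of~\cite{BFIMZ}. We also obtain the bound conjectured by Anosov~\cite{Anosov}
for this class of metrics, with no nondegeneracy assumption.

\begin{corollary}\label{count}
A Finsler metric of flag curvature~$1$ on $S^n$ has either exactly
$2\lfloor\frac{n+1}2\rfloor$ or infinitely many prime closed geodesics.
\end{corollary}

The proof gives a description of the metrics as well. On $\C^{n+1}$ put
$$
t_0(z)=\textstyle\sum z_j^2,\qquad R^B_c=e^{ic}e^{-cB}\quad(c\in\C).
$$
A \textit{pair} $(B,P)$ consists of a matrix $B$ as above and a totally real
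submanifold $P\cong S^n$ of the quadric $\{t_0=1\}$ with $R^B_\pi P=P$. Two
pairs are \textit{equivalent} if a polynomial automorphism of $\C^{n+1}$
preserves $t_0$, intertwines the two actions and takes one sphere to the other.
A \textit{disc} of $(B,P)$ is a holomorphic map $f$ from the unit disc $\Delta$
to $\C^{n+1}$, smooth up to the boundary, such that
$$
t_0(f(\lambda))=\lambda,\qquad
\gamma_f(s):=R^B_{-s}f(e^{2is})\in P\quad\text{for all }s\in\R .
$$
We call the pair \textit{admissible} if $P$ carries a Finsler metric of flag
curvature~$1$ all of whose unit speed geodesics have the form~$\gamma_f$.

\begin{theorem}\label{discs}
An admissible pair carries only one such metric, and this gives a bijection
between equivalence classes of admissible pairs and isometry classes of Finsler
metrics of flag curvature~$1$ on~$S^n$. The geodesic flow associated with
$(B,P)$ is conjugate to that of~$F_B$. The admissible pairs form a
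$C^\infty$-open subset of the set of all pairs, and it contains every $(B,S^n)$.
\end{theorem}

In particular, each Katok flow comes from an infinite-dimensional family of
metrics, see Remark~\ref{many}. For metrics on $S^2$ with all geodesics closed,
Lange and Mettler~\cite{LaMe} gave a description by Weyl connections on spindle
orbifolds and constructed deformations by twistor methods.

Our starting point is Bryant's discovery~\cite{Bryant} that the space of
geodesics is K\"ahler. When all geodesics have length $2\pi$, this space is a
manifold, to which the theorem of Kobayashi and Ochiai~\cite{KO} can be applied.
In general it is at best an orbifold. We instead associate with $F$ a complex
cone of dimension $n+1$, and identify it with $\C^{n+1}$ by the following
result.

\begin{theorem}\label{smooth}
An isolated Fano cone singularity of dimension $N\ge2$ with minimal log
discrepancy at least $N$ is a smooth point.
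\end{theorem}

Shokurov conjectured that the minimal log discrepancy is at most the dimension.
This was proved for isolated Fano cones by Li and Zhou~\cite{LZ}, and in general
in a recent preprint of Landi~\cite{Landi}. Li and Zhou left the equality case,
Theorem~\ref{smooth}, as a conjecture. We use their existence theorem for
orbifold rational curves. Partial results on a closely related problem are due
to Gathercole and Simeonov~\cite{GS}, who also suggest computing the Hilbert
function as a first step.

We do not know an explicit criterion for a pair to be admissible, nor whether
$M$ itself is always diffeomorphic to the space form in Theorem~\ref{main}.

The cone is constructed in Section~\ref{sec:cone}. Section~\ref{sec:smooth}
contains the proof of Theorem~\ref{smooth} and uses no Finsler geometry.
Theorems~\ref{main} and~\ref{invariant} and Corollary~\ref{count} are deduced in
Section~\ref{sec:flow}, and Theorem~\ref{discs} in Section~\ref{sec:discs}.

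\section{The isometry $\psi$ and the cone of a Finsler sphere}\label{sec:cone}

Let $(M^n,F)$ be closed and simply connected, with flag curvature~$1$, and put
$N=n+1$. We need the following facts, see \cite{Shen} and \cite[\S2]{BFIMZ}.
The manifold $M$ is homeomorphic to $S^n$, and unit speed geodesics minimize up
to time~$\pi$. There is an isometry $\psi$ without fixed points such that
$\gamma(s+\pi)=\psi(\gamma(s))$ for each such geodesic. It is central in the
compact Lie group $G=\Isom(F)$.

Let $\Sigma=\mathrm{U}(M)$, let $\varphi_s$ be the geodesic flow and $\xi$ its
generator. For $v\in\Sigma$ let $V_v$ be the orthogonal complement of $v$ for the
fundamental tensor~$g_v$. It is the tangent space of the indicatrix at~$v$, and
we orient it by an orientation of~$M$. Tangent vectors to $\Sigma$ at $v$
correspond to Jacobi fields
\begin{equation}\label{jacobi}
\alpha\,\dot\gamma_v(s)+a\cos s+b\sin s
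\end{equation}
along the geodesic $\gamma_v$, where $\alpha\in\R$ and $a,b\in V_v$ are extended
by parallel translation. We regard $\alpha,a,b$ as $1$-forms on~$\Sigma$. Then
$\alpha$ is the Hilbert form, and $d\alpha=\sum b^j\wedge a^j$ in an orthonormal
frame $e_j$ of~$V$. Up to parallel translation, $\varphi_s$ multiplies $a\pm ib$
by $e^{\mp is}$. For $e\in V_v$, we denote by $e^{\rm h}$ and $e^{\rm v}$ the
vectors with $(\alpha,a,b)=(0,e,0)$ and $(0,0,e)$.

Let $R$ be a holomorphic action of $\C$ on a complex manifold. A
\textit{potential} for $R$ is a smooth proper real function $h$ with
$h\circ R_c=h-\im c$ such that $i\partial\bar\partial h$ is positive definite
transversally to the orbits. The orbit directions automatically lie in the
kernel of $i\partial\bar\partial h$, so the last condition says that $\{h=0\}$
is strictly pseudoconvex. We write $J$ for the complex structure and $\{\nu\}$
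for the fractional part of~$\nu$.

\begin{proposition}\label{cone}
There is a connected complex $N$-manifold $Z$ with a holomorphic action $R$ of
$\C$, a commuting action of $G$ by biholomorphisms, and a $G$-invariant
holomorphic function $t$ without critical points, such that:
\begin{enumerate}
\item[(a)] $t\circ R_c=e^{2ic}t$, the isometry $\psi$ acts as $R_{-\pi}$, and
$W=\{t=1\}$ is $G$-equivariantly homeomorphic to $TM$.
\item[(b)] $R$ has a $G$-invariant potential $\tilde h$. The manifold
$\{t=\tilde h=0\}$ is $G$-equivariantly diffeomorphic to $\Sigma$, in such a way
that $\varphi_s=R_{-s}$ and $\alpha=d\tilde h\circ J$.
\item[(c)] There is a continuous nowhere zero $(N,0)$-form $\Omega$ with
$R_c^*\Omega=e^{iNc}\Omega$.
\item[(d)] If $R_Tx=x$ with $T>0$, and $e^{2\pi i\nu_j}$ are the eigenvalues of
$dR_T$ on $T_xZ$, then $NT/2\pi+\sum_j\{-\nu_j\}\ge N$.
\end{enumerate}
\end{proposition}

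The proof occupies the rest of this section. The hypersurface $W$ is a Finsler
version of the Grauert tubes of \cite{GuSt,LS}, compare~\cite{DK}. The idea of
collapsing the boundary of a disc bundle to a totally real submanifold is due to
LeBrun and Mason~\cite{LeMa}.

Let $\cU$ be the quotient of $\Sigma\times\Delta\times\C$ by the free and proper
action
$(v,\lambda,\eta)\mapsto(\varphi_sv,e^{-2is}\lambda,\eta+s)$ of~$\R$, and let
$\Xi$ be the generator of this action. The forms
$$
\theta_0=d\eta-\alpha,\qquad
\theta_1=e^{i\eta}\bigl((a+ib)+\lambda(a-ib)\bigr),\qquad
\theta_2=e^{2i\eta}(d\lambda+2i\lambda\alpha)
$$
vanish on $\Xi$ and are invariant, where $\R$ acts on $V$ by parallel
translation. Since $|\lambda|<1$, their $N$ components span the $(1,0)$-forms of
an almost complex structure on~$\cU$.

This structure is integrable. Indeed, the common kernel of the $\theta_k$ on
$\Sigma\times\Delta\times\C$ is $\Xi$-invariant, and it is spanned by $\Xi$,
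$\partial_{\bar\lambda}$, $\partial_{\bar\eta}$ and the fields
$$
D_j(\lambda)=(1+\lambda)e_j^{\rm v}+i(\lambda-1)e_j^{\rm h}.
$$
The $D_j$ are holomorphic in $\lambda$ and independent of~$\eta$, so it suffices
to show that $\alpha$ and $(a+ib)+\lambda(a-ib)$ vanish on $[D_j,D_k]$. These
are polynomial identities in~$\lambda$. They hold for $\lambda=e^{2is}$ with $s$
real, since by \eqref{jacobi} the $D_j$ then span the complexified tangent
spaces of the fibers of $v\mapsto\gamma_v(s)$. Hence they hold for
all~$\lambda$.

The group $G$ acts on $\cU$ through its action on~$\Sigma$. Put
$$
R_c[v,\lambda,\eta]=[v,\lambda,\eta+c],\qquad t=\lambda e^{2i\eta},\qquad
h=-\im\eta,\qquad \tau=-\tfrac12\log|\lambda|=h-\tfrac12\log|t| .
$$
The action $R$ is holomorphic and $R_c^*\theta_k=e^{ikc}\theta_k$. Since
$\varphi_\pi=d\psi$, the isometry $\psi$ acts as $R_{-\pi}$. Since
$dt=\theta_2+2it\theta_0$, the function $t$ is holomorphic without critical
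points. We identify $TM\setminus M$ with $\{t=1\}\subset\cU$ by
$\tau v\mapsto[v,e^{-2\tau},-i\tau]$. Its $(1,0)$-forms are then spanned by
\begin{equation}\label{forms}
\alpha+i\,d\tau,\qquad a^j\cosh\tau+i\,b^j\sinh\tau .
\end{equation}

\begin{lemma}\label{tube}
This complex structure extends to make the topological space $TM$ a complex
manifold $W$, on which $G$ acts by biholomorphisms and in which $M$ is a smooth
totally real submanifold. The map $\Sigma\times[0,\infty)\to W$,
$(v,\tau)\mapsto\tau v$, is smooth. If a smooth curve $c$ in $W$ has
$c(0)=p\in M$ and $\dot c(0)=Jv$ with $v\in T_pM$, then
$\tau(c(\epsilon))=\epsilon F(v)+o(\epsilon)$ as $\epsilon\to0^+$.
\end{lemma}

\begin{proof}
Let $x$ be a chart on~$M$. By Borel's lemma, there is a smooth $\C^n$-valued map
$\Phi(v,\tau)$ whose Taylor series in $\tau$ is obtained from that of
$x(\gamma_v(s))$ by setting $s=i\tau$. Thus $\Phi=x+i\tau v+O(\tau^2)$. Near
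$\tau=0$, it lifts to a diffeomorphism into the oriented real blow-up of $\C^n$
along~$\R^n$. It therefore defines a topological chart of $TM$ near the zero
section, smooth off the zero section.

By \eqref{forms}, the $(0,1)$-vectors are spanned by $L_0=\xi+i\partial_\tau$ and
$L_j=e_j^{\rm v}\cosh\tau-ie_j^{\rm h}\sinh\tau$. The fields $\xi-\partial_s$ and
$e_j^{\rm v}\cos s-e_j^{\rm h}\sin s$ annihilate $x(\gamma_v(s))$. Hence the
matrix $(L\Phi)$ vanishes to infinite order at $\tau=0$. On the other hand,
$L_0\bar\Phi=2v+O(\tau)$ and $L_j\bar\Phi=-2i\tau e_j+O(\tau^2)$, so
$\tau(L\bar\Phi)^{-1}$ is smooth. The Beltrami matrix $(L\bar\Phi)^{-1}(L\Phi)$
of $\Phi_*J$ is therefore smooth on the blow-up and flat along its boundary. So
it descends to a smooth matrix that is flat along~$\R^n$.

Thus $\Phi_*J$ extends smoothly across $\R^n$, where it agrees with the standard
structure. It is integrable by continuity, and the Newlander--Nirenberg theorem
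gives holomorphic charts. The transition maps and the elements of $G$ are
continuous, and holomorphic off a totally real submanifold. Hence they are
holomorphic. The remaining claims follow from the expansion of~$\Phi$.
\end{proof}

The map $(x,c)\mapsto R_cx$ identifies $\cU\cap\{t\ne0\}$ with the quotient of
$(W\setminus M)\times\C$ by $(x,c)\sim(\psi x,c+\pi)$. We define $Z$ by gluing
$\cU$ to $(W\times\C)/{\sim}$ along this set. The actions and the functions $t$,
$h$, $|\lambda|$ extend to~$Z$. The space $Z$ is Hausdorff, because the
continuous function $|\lambda|$ separates $\{t=0\}$ from the added points. This
gives~(a). For $v\in\Sigma$, the map $f_v(\lambda)=[v,\lambda,0]$ is holomorphic
on~$\Delta$, and
\begin{equation}\label{fv}
f_v(e^{2i(s+i\tau)})=R_{s+i\tau}(\tau\,\varphi_sv).
\end{equation}
So these maps extend to a smooth map $\Sigma\times\bar\Delta\to Z$ with image
$\{h=0\}$. In particular $h$ is proper.

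We turn to (b). On $\cU$ we have $\partial h=\frac i2\theta_0$. Hence
$dh\circ J=-\re\theta_0$, which restricts to $\alpha$ on $\Sigma=\{[v,0,0]\}$, and
\begin{equation}\label{levi}
i\partial\bar\partial h=-\tfrac12d\alpha
=\frac{i\,e^{-2h}\sum\theta_1^j\wedge\bar\theta_1^j}{4(1-|\lambda|^2)} .
\end{equation}
Let $\hat h=h+\frac12\log(1+|\lambda|^2)$. Where $t\ne0$, we have
$\hat h=\frac12\log|t|+\frac12\log(2\cosh2\tau)$ and
$\partial\tau=-\theta_2/4t$. This gives, on all of $\cU$ by continuity,
$$
i\partial\bar\partial\hat h
=\frac{i\,e^{-2h}\sum\theta_1^j\wedge\bar\theta_1^j}{4(1+|\lambda|^2)}
+\frac{i\,e^{-4h}\,\theta_2\wedge\bar\theta_2}{2(1+|\lambda|^2)^2}.
$$
It remains to smooth $\hat h$ near the added points. The function
$\varrho=\frac12\log\cosh2\tau$ on $W$ vanishes exactly on $M$ and is strictly
plurisubharmonic elsewhere. Cutting off the squared distance to $M$ in a
$G$-invariant Hermitian metric, we get a smooth invariant function $\delta$ with
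compact support that is strictly plurisubharmonic on $\{\varrho\le2r\}$ for some
$r>0$. Let $\chi$ be smooth and convex, zero exactly on $(-\infty,r]$, and
eventually of slope~$1$. For small $\epsilon>0$, the function
$\chi(\varrho)+\epsilon\delta$ is smooth and strictly plurisubharmonic on~$W$.
After adding a constant, it equals $\hat h$ outside a compact set. Extending it
by $\tilde h\circ R_c=\tilde h-\im c$, and by $\hat h$ near $\{t=0\}$, we obtain
the potential in~(b).

For (c), start with
$\theta_0\wedge\theta_2\wedge\theta_1^1\wedge\dots\wedge\theta_1^{n-1}$ on~$\cU$,
which has weight~$N$. Along $W\setminus M$ it is a constant times
$dt\wedge\Omega_W$, where $\Omega_W$ is the product of the forms~\eqref{forms}.
Let $\mu$ be a positive volume form on $M$, invariant under $G$ up to sign, and
put $k(v)=\mu(v,e_1,\dots,e_{n-1})>0$. Compare $\Omega_W$ with a local
holomorphic volume form of $W$ by evaluating both on
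$\xi,e_1^{\rm h},\dots,e_{n-1}^{\rm h}$. By Lemma~\ref{tube}, this shows that
$k\,\Omega_W$ extends continuously to $M$, where it equals the complexification
of~$\mu$. We obtain $\Omega$ by multiplying our form by a positive $R$-invariant
function that equals $k$ on $W$ for small $\tau$ and equals $1$ for
large~$\tau$.

Finally, (d) is trivial for $T\ge2\pi$. Suppose $T<2\pi$. If $t(x)\ne0$, then
$T=\pi$, which is impossible since $\psi$ has no fixed point on~$W$. So $t(x)=0$,
and $T$ is the length of a closed geodesic. Hence $d:=T/2\pi>\frac12$. Parallel
translation around this geodesic lies in $\mathrm{SO}(V_v)$, so its eigenvalues
can be written as $e^{2\pi i\kappa_j}$ with $|\kappa_j|\le\frac12$ and
$\sum\kappa_j=0$. The coframe $\theta_k$ shows that the $\nu_j$ are $0$, $2d$ and
the $n-1$ numbers $d+\kappa_j$. The expression in (d) is thus
$\lceil2d\rceil+\sum\lceil d+\kappa_j\rceil\ge2+(n-1)=N$.
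Proposition~\ref{cone} is proved.

\section{Orbifold curves and the proof of Theorem~\ref{smooth}}\label{sec:smooth}

In this section, $X=\operatorname{Spec}\cS$ is a normal affine variety of
dimension $N\ge2$, where $\cS=\bigoplus_{k\ge0}\cS_k$ and $\cS_0=\C$. We assume
that the corresponding action of $\C^*$ is effective and that the complement $Z$
of the vertex is smooth. Then $Q=[Z/\C^*]$ is a projective orbifold, which we
treat as a Deligne--Mumford stack. It has an ample line bundle $\cO(1)$ with
$H^0(\cO(k))=\cS_k$. Put $u=c_1(\cO(1))$. The Fano condition is that
$c_1(Q)=Au$ in rational cohomology, with $A>0$.

If $g\in\C^*$ fixes $x\in Z$ and has eigenvalues $e^{2\pi i\nu_j}$ on $T_xZ$, let
$\age_x(g)=\sum\{\nu_j\}$. For $g=e^{2\pi id}$ with $d\in\mathbb{Q}$, put
$$
\ell(x,d)=Ad+\age_x(g^{-1}).
$$
If $m$ is the dimension of the fixed set $Z^g$ at $x$, then
\begin{equation}\label{dual}
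\ell(x,d)+\ell(x,-d)=\age_x(g)+\age_x(g^{-1})=N-m .
\end{equation}
The minimal log discrepancy of an isolated Fano cone is the minimum of
$\ell(x,d)$ over $d>0$, see \cite[\S2]{LZ}. Theorem~\ref{smooth} therefore
follows from the next statement, which is the form we will apply.

\begin{proposition}\label{linear}
If $\ell(x,d)\ge N$ whenever $d>0$ and $e^{2\pi id}$ fixes $x$, then $\cS$ is a
polynomial ring on $N$ homogeneous generators.
\end{proposition}

We assume this hypothesis for the rest of the section. By a \textit{teardrop} we
mean a nonconstant representable morphism $\mathbb{P}(1,r)\to Q$, where $r\ge1$.
Its degree with respect to $u$ is $k/r$ with $k$ prime to $r$, and it is given by
a map $f\colon\C^2\setminus\{0\}\to Z$ with
\begin{equation}\label{tear}
f(cz_1,c^rz_2)=c^k\cdot f(z_1,z_2).
\end{equation}
Its orbifold point lies in the sector of $e^{2\pi ik/r}$. Here the
\textit{sector} of $g$ is $[Z^g/\C^*]$. We use the following known results.

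\begin{enumerate}
\item[(i)] Every Fano orbifold contains a teardrop. This is proved in
\cite[\S2]{LZ} by Mori's method.

\item[(ii)] Twisted stable maps to $Q$ of genus $0$ and degree $d$ form a proper
stack, whose coarse space is finite over the space of stable maps to the coarse
space of~$Q$~\cite{AV}. Their domains have orbifold points only at nodes and
markings. If the markings lie in the sectors of $g_1,\dots,g_j$, then
$g_1\cdots g_j=e^{2\pi id}$, and the virtual dimension is
$Ad+N-4+j-\sum\age(g_i)$.

\item[(iii)] The three-point Gromov--Witten invariants, weighted by $q^d$, define
an associative, graded commutative product $*$ on the cohomology of the union of
the sectors, with rational powers of $q$ adjoined~\cite{AGV,CR}. For a class
$\beta\in H^j$ on the sector of $g$, the degree of $q^d\beta$ is
$j/2+\age(g)+Ad$. The divisor equation holds, and $u*\beta$ equals $u\cup\beta$
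plus terms with positive powers of~$q$.

\item[(iv)] $H^j(Q,\cO(k))=0$ for $j>0$ and $k>-A$, see~\cite{Baily}. By
Kawasaki's Riemann--Roch theorem~\cite{Kawasaki}, $\chi(\cO(k))$ is a sum of terms
$g^{-k}p_C(k)$, one for each component $C$ of the sector of each~$g$. If
$\dim C=m-1$, then $p_C$ is a polynomial of degree $m-1$. Its leading coefficient
has modulus $\frac1{(m-1)!}\bigl(\int_Cu^{m-1}\bigr)\prod|1-\varepsilon|^{-1}$,
where $\varepsilon$ runs over the eigenvalues of $g$ on the normal bundle.
\end{enumerate}

The degrees of teardrops have bounded denominators, so there is one of least
degree~$d_0$. Let $C_0$ be the component of the sector of $e^{2\pi id_0}$ that
contains its orbifold point.

\begin{lemma}\label{curves}
On $C_0$ we have $\ell(x,d_0)=N$. Any $p\in C_0$ is joined to any other point
$p'$ of $Q$ by a teardrop of degree $d_0$ with its orbifold point at~$p$. The
invariant $\langle[\mathrm{pt}_{C_0}],[\mathrm{pt}_Q]\rangle_{d_0}$ is positive.
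\end{lemma}

\begin{proof}
Let $\cM$ be the stack of twisted stable maps of genus $0$ and degree $d_0$ with
two markings, the first in $C_0$ and the second untwisted. Let
$\mathrm{ev}\colon\cM\to C_0\times Q$ be the evaluation map, followed by passage
to coarse spaces.

Suppose that the domain of such a map is reducible. A leaf of its dual tree that
does not carry the first marking has at most two special points and at most one
orbifold point. It is therefore a teardrop, and it has the whole degree~$d_0$.
So there is only one such leaf. The remaining leaf is contracted, and by
stability it carries both markings. Thus all domains over $(p,p')$ are
irreducible when $p\ne p'$.

Such a fiber of $\mathrm{ev}$ is finite, by the usual bend-and-break argument.
Namely, embed the coarse space of $Q$ in a projective space. Maps of
$\mathbb{P}^1$ of a given degree sending $0,\infty$ to $p,p'$ are, up to
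reparametrization and a finite group, vector polynomials with prescribed first
and last coefficients. They form a quasi-affine variety, in which the image of
the proper fiber is finite. Now use~(ii).

Let $\dim C_0=m-1$. By (ii) and \eqref{dual}, the virtual dimension of $\cM$ is
$$
\ell(x,d_0)+m-2\ \ge\ N+m-2=\dim(C_0\times Q).
$$
Every component of $\cM$ has at least the virtual dimension, and some component
has points with $p\ne p'$. Hence equality holds and $\mathrm{ev}$ is surjective.
Over $\{p\ne p'\}$ the stack $\cM$ has the expected dimension, so there its
virtual class is its fundamental cycle. The push-forward of the virtual class is
thus a positive multiple of $[C_0\times Q]$.
\end{proof}

Let $Q_d$ be the sector of $e^{-2\pi id}$. Put $m(d)=\dim Q_d+1$, and $m(d)=0$ if
$Q_d$ is empty. Let $w$ be the largest order of a stabilizer in~$Z$.

\begin{lemma}\label{quantum}
Each nonempty $Q_d$ is connected. For $d>0$, the value of $\ell(x,d)$ on it is
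$\sum_{0\le d'<d}m(d')$. In particular, $A=\sum_{0\le d<1}m(d)$ and $d_0=1/w$.
\end{lemma}

\begin{proof}
By the relation $g_1g_2g_3=e^{2\pi id}$ in (ii), the space
$\cH=\bigoplus_{d\in\mathbb{Q}}q^dH^*(Q_d;\C)$ is a graded subring for~$*$. A
component of $Q_d$ of dimension $m-1$ contributes degrees between $\ell(x,d)$ and
$\ell(x,d)+m-1$. These are at least $N$ if $d>0$, and by \eqref{dual} they are at
most $-1$ if $d<0$. Hence the part of $\cH$ with degrees in $(-1,0]$ is
$\C\cdot1$.

By Lemma~\ref{curves} and \eqref{dual}, the element
$q^{-d_0}[\mathrm{pt}_{C_0}]\in\cH$ has degree~$-1$. Its product with $u$ is
therefore a multiple of~$1$. Up to a positive normalizing factor, the coefficient
is
$$
\langle u,[\mathrm{pt}_{C_0}],[\mathrm{pt}_Q]\rangle_{d_0}
=d_0\,\langle[\mathrm{pt}_{C_0}],[\mathrm{pt}_Q]\rangle_{d_0}>0 .
$$
So $u$ is invertible. As it has degree $1$, we conclude that $\cH=\C[u,u^{-1}]$.

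Each graded piece of $\cH$ thus has dimension at most one. Consequently the power
$u^{*k}$ is supported on a single component of a single $Q_{d(k)}$. By (iii),
either $u^{*(k+1)}=u\cup u^{*k}$ or $d(k+1)>d(k)$. So the powers of $u$ run
through the nonempty $Q_d$ in increasing order of $d$. It follows that each $Q_d$
is connected, with cohomology spanned by the cup powers of~$u$. Exactly $m(d)$ of
these are nonzero, since $u$ is ample. Counting the powers from $u^{*0}$ up to
the unit class of $Q_d$ gives the formula for~$\ell$.

For $d=1$ this formula gives~$A$. For $d=d_0$ it gives $m(d')=0$ for $0<d'<d_0$,
because $m(0)=N$. Hence $d_0=1/w$.
\end{proof}

Next we compute the Hilbert series, in the manner of Kobayashi and
Ochiai~\cite{KO}. The number $m(d)$ depends only on the denominator of $d$, and
it vanishes if that denominator exceeds~$w$. So there are unique integers
$n_1,\dots,n_w$, a priori of either sign, with $m(d)=\sum_{kd\in\Z}n_k$. Then
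$$
\Pi(z):=\prod_{0\le d<1}(1-e^{2\pi id}z)^{m(d)}=\prod_{k=1}^w(1-z^k)^{n_k}.
$$
By Lemma~\ref{quantum}, this polynomial has degree $A=\sum kn_k$, and
$\ell(x,d)=\sum n_k\lceil kd\rceil$ for $d>0$.

By (iv), the sequence $\chi(\cO(k))$, $k\in\Z$, satisfies the linear recurrence
of order $A$ given by~$\Pi$. It equals $\dim\cS_k$ for $k\ge0$ and vanishes for
$-A<k<0$. Therefore
\begin{equation}\label{hilbert}
\sum_{k\ge0}\dim\cS_k\,z^k=1/\Pi(z).
\end{equation}

Fix a point $x_0\in Z$ whose stabilizer is the group $\mu_w$ of $w$-th roots of
unity. Let $w_1,\dots,w_N\in\{1,\dots,w\}$ be the weights of $\mu_w$ on
$T_{x_0}Z$, where $w_1=w$ belongs to the direction of the orbit. The next proof
is a variant of that of Franz's independence lemma, which is used for a similar
purpose in~\cite{AB}.

\begin{lemma}\label{weights}
$\Pi(z)=\prod_{j=1}^N(1-z^{w_j})$.
\end{lemma}

\begin{proof}
Put $\delta_k=\#\{j\mid w_j=k\}-n_k$ and $\zeta=e^{2\pi i/w}$. We have to show
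that $\delta=0$. Let $l\ge1$. The fixed set of $\zeta^l$ is connected and contains
$x_0$. Computing its dimension and $\ell(x_0,l/w)-Al/w$ in two ways, we get
\begin{equation}\label{two}
\sum_{\zeta^{kl}=1}\delta_k=0,\qquad \sum_k\delta_k\{-kl/w\}=0 .
\end{equation}
In particular $\sum\delta_k=0$. Using the principal branch, define
$$
E(l)=\sum_{\zeta^{kl}\ne1}\delta_k\log(1-\zeta^{kl}).
$$
For $\nu\notin\Z$, the argument of $1-e^{2\pi i\nu}$ is $\pi(\frac12-\{-\nu\})$.
Hence $\im E(l)=0$ by~\eqref{two}. Now compare the moduli of the leading terms of
the two sides of \eqref{hilbert} at the pole $z=\zeta^l$. With $d=l/w$, (iv) gives
$$
e^{\re E(l)}=\Bigl(\int_{Q_d}u^{m(d)-1}\Bigr)\prod_{kd\in\Z}k^{n_k}.
$$
The right side depends only on the order of~$\zeta^l$. So $E(cl)=E(l)$ for every
unit $c$ modulo~$w$.

Let $\phi(l)=\sum_k\delta_k\zeta^{kl}$. By the series for the logarithm and the
first equation in \eqref{two}, we have the convergent expansion
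$E(l)=-\sum_{j\ge1}\phi(jl)/j$. For a Dirichlet character $\chi$ modulo $w$, put
$\phi_\chi(l)=\sum_c\bar\chi(c)\phi(cl)$, the sum being over the units.

The first equation in \eqref{two} implies, by induction on the order, that
$\delta$ has sum zero over the elements of any given order in $\Z/w$. Hence
$\phi_\chi=0$ for the principal character. For any other $\chi$, the invariance of
$E$ gives $\sum_j\phi_\chi(jl)/j=0$ for all~$l$. With $\mu$ the M\"obius function,
it follows that
$$
L(1,\chi)\,\phi_\chi(l)=\sum_{\gcd(j,w)=1}\frac{\phi_\chi(jl)}j
=\sum_{r\mid w}\frac{\mu(r)}r\sum_{j\ge1}\frac{\phi_\chi(jrl)}j=0 .
$$
By Dirichlet's theorem $L(1,\chi)\ne0$. So every $\phi_\chi$ vanishes. Hence
$\phi=0$, and $\delta=0$ by Fourier inversion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
Take a $\mu_w$-invariant transversal to the orbit at $x_0$, with coordinates
$y_2,\dots,y_N$ centered at $x_0$, of weights $w_2,\dots,w_N$. Give the monomial
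$y^I$ the weight $|I|=\sum I_jw_j$. The Taylor series of $\sigma\in\cS_k$ on the
transversal contains only monomials with $|I|\equiv k\bmod w$. Let $j_k\sigma$ be
the part with $|I|\le k$.

We claim that $j_k$ is injective. Let $f$ be a teardrop of degree $1/w$ as in
\eqref{tear}, with $f(0,1)=x_0$. For small $z$, write $f(z,1)=c(z)\cdot y(z)$ with
$c(0)=1$ and $y(z)$ in the transversal. Then $y(0)=0$ and
$y(\zeta z)=\zeta\cdot y(z)$, so $y_j(z)=O(z^{w_j})$. If $j_k\sigma=0$, it follows
that $\sigma(f(z,1))=O(z^{k+1})$. But $\sigma\circ f$ is a weighted homogeneous
polynomial of degree $k$, in which $z_1$ has weight~$1$. So $\sigma\circ f=0$. By
Lemmas~\ref{curves} and~\ref{quantum}, these teardrops cover~$Q$, and hence
$\sigma=0$.

By \eqref{hilbert} and Lemma~\ref{weights}, $\dim\cS_k$ is exactly the number of
monomials with $|I|\le k$ and $|I|\equiv k\bmod w$. So $j_k$ is a bijection onto
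their span. Choose $\sigma_i\in\cS_{w_i}$ with $j_w\sigma_1=1$ and
$j_{w_i}\sigma_i=y_i$ for $i\ge2$. The monomials of degree $k$ in the $\sigma_i$
have distinct terms $y^I$ of lowest weight. They are therefore linearly
independent, and by the dimension count they form a basis of~$\cS_k$.
\end{proof}

\section{The proofs of Theorems~\ref{main} and~\ref{invariant}}\label{sec:flow}

We return to the notation of Section~\ref{sec:cone}.

\begin{proposition}\label{normal}
There is a biholomorphism $Z\to\C^N\setminus\{0\}$ that takes $t$ to $t_0$, the
action $R$ to $R^B$ for some $B\in\mathfrak{so}(N)$ with $\|B\|<1$, and the action
of $G$ to a faithful representation in $\mathrm{O}(N)$.
\end{proposition}

\begin{proof}
The group $K$ generated by $G$ and $R_\R$ is a quotient of
$(G\times\R)/\langle(\psi,\pi)\rangle$, so it is a compact Lie group. The closure
$\mathbb{T}$ of $R_\R$ is a central torus, and $t$ and $\Omega$ are eigenvectors
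for it. Let $Y$ be the generator of~$R_s$, and let $Y'$ be a nearby element of the
Lie algebra of~$\mathbb{T}$.

The field $JY'$ is invariant under $R$, which acts cocompactly. So $JY'$ is
complete, and $d\tilde h(JY')$ is uniformly close to~$-1$. Thus $Y'$ generates a
holomorphic action $R'$ of~$\C$, and each orbit of $R'_{i\R}$ meets
$\{\tilde h=0\}$ once, transversally. Hence $R'$ has a potential with this zero
set. We have $(R'_s)^*\Omega=e^{iN's}\Omega$ for real $s$, with $N'$ close to~$N$.

Suppose that $R'_Tx=x$ with $T>0$, and that $dR'_T$ has eigenvalues
$e^{2\pi i\nu_j}$ at~$x$. Their product is $e^{iN'T}$, so
$$
\ell'=N'T/2\pi+\textstyle\sum\{-\nu_j\}
$$
is an integer. We claim that $\ell'\ge N$ if $Y'$ is close enough to~$Y$.
Otherwise there are $Y_k\to Y$, points $x_k\in\{\tilde h=0\}$ and periods $T_k>0$
with $\ell'\le N-1$. This bounds $T_k$ from above. The $T_k$ are also bounded away
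from zero, since $Y$ has no zeros. As the fractional part is lower
semicontinuous, a limit of $(x_k,T_k)$ contradicts Proposition~\ref{cone}(d).

Choose such a $Y'$ that generates a circle. Then $R'$ factors through an
effective action of~$\C^*$. The potential makes $Z$ the cone over a compact
quasi-regular Sasakian manifold. Such a cone is the complement of the vertex in a
normal affine variety as in Section~\ref{sec:smooth}, see \cite{Baily,vC}. If
$T_0$ is the period of the circle, the form $\Omega$ shows that $c_1(Q)=Au$ with
$A=N'T_0/2\pi$. Moreover $\ell'=\ell(x,T/T_0)$. By Proposition~\ref{linear}, we
have $Z=\C^N\setminus\{0\}$, and $\C^*$ acts linearly with positive weights.

The group $K$ acts on $\cS$ by graded automorphisms. Let $\mathfrak m$ be the
ideal of the origin. A homogeneous basis of a $K$-invariant complement of
$\mathfrak m^2$ in $\mathfrak m$ gives coordinates in which $K$ acts linearly.

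Now $t$ is a weighted homogeneous polynomial without critical points outside the
origin. So $\{t=1\}$ is its Milnor fiber, whose $n$-th Betti number is the Milnor
number~\cite{Milnor}. Since $W$ is homotopy equivalent to $S^n$, this number
is~$1$. Thus the origin is a nondegenerate critical point of~$t$.

Write $t=t_2+t_k+\cdots$ in terms of ordinary degree, where $k\ge3$ and
$t_2(z)=\beta(z,z)$ for a nondegenerate symmetric form~$\beta$. Define $\Theta(z)$
by $2k\,\beta(\,\cdot\,,\Theta(z))=dt_k|_z$. The forms $t_2$ and $t_k$ transform
under $K$ by the same character, so $\Id-\Theta$ commutes with~$K$. It is tangent
to the identity and commutes with the contracting action of~$\C^*$, so it is an
automorphism. By Euler's identity, $t\circ(\Id-\Theta)=t_2+O(|z|^{k+1})$. The
weights bound the ordinary degree of $t$, so after finitely many steps $t=t_2$.

The group $G$ and the maps $e^{-is}R_s$, $s\in\R$, now generate a relatively
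compact subgroup of the complex orthogonal group of~$t$. After a linear change of
coordinates, $t=t_0$ and this subgroup lies in $\mathrm{O}(N)$. Hence $R=R^B$ with
$B\in\mathfrak{so}(N)$. The origin is the end of $Z$ at which
$\tilde h\to-\infty$, so $R_{i\tau}=e^{-\tau(1+iB)}$ tends to zero as
$\tau\to\infty$. Thus $1+iB$ is positive definite, that is, $\|B\|<1$. The action
of $G$ is faithful because it is so on $M\subset W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
First let $M$ be simply connected. In the punctured null cone
$Z_0=\{t_0=0\}\setminus\{0\}$, consider the strictly pseudoconvex hypersurface
$$
L=\{x+iy\mid |x|=|y|=1,\ x\perp y\}.
$$
It is invariant under $G$ and $R_\R$. Since $1+iB$ is positive definite, it meets
each orbit of $R_{i\R}$ once, transversally. So it is the zero set of a
$G$-invariant potential $h_1$ on~$Z_0$. Let $h_0=\tilde h|_{Z_0}$.

For $0\le r\le1$, the function $h_r=(1-r)h_0+rh_1$ is again a potential. The form
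$dh_r\circ J$ descends to a form $\alpha_r$ on the compact manifold $Z_0/R_{i\R}$.
As $d\alpha_r=-2i\partial\bar\partial h_r$, it is a $G$-invariant contact form
whose Reeb flow is $R_{-s}$, independently of~$r$. We now apply Moser's argument.
Since $\alpha_1-\alpha_0$ vanishes on the Reeb field, there is a unique field
$X_r\in\ker\alpha_r$ with $\iota_{X_r}d\alpha_r=\alpha_0-\alpha_1$. Its flow is
$G$-equivariant, and at time $1$ it pulls $\alpha_1$ back to~$\alpha_0$.

By Proposition~\ref{cone}(b), $\alpha_0$ is the Hilbert form of~$F$. On $L$, the
forms $\alpha_1$ and $\langle y,dx\rangle$ have the same kernel, namely the complex
tangent space. Along the flow $R_{-s}$ we have $\dot x=y+Bx$. Hence
$$
\alpha_1=\frac{\langle y,dx\rangle}{1+\langle y,Bx\rangle}.
$$
This is the pull-back of the Liouville form on $\{F_B^*=1\}$ under fiberwise
rescaling, that is, the Hilbert form of~$F_B$.

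In general, the universal cover $\tilde M$ is closed by the Bonnet--Myers theorem,
and we apply the above to it. The deck group $\Gamma$ acts freely on
$T\tilde M\cong\{t_0=1\}$, and hence on the real sphere $S^n\subset\{t_0=1\}$. It
commutes with~$B$. The equivariant diffeomorphism descends to the quotients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariant} and Corollary~\ref{count}]
By Theorem~\ref{main}, it suffices to consider the flows $R^B_{-s}$ on~$L$. Let
$r=\lfloor N/2\rfloor$. The eigenvalues of $1+iB$ are
$1\pm\beta_1,\dots,1\pm\beta_r$, together with $1$ if $N$ is odd. The
$\beta_j\in[0,1)$ are arbitrary, and they determine $B$ up to conjugation in
$\mathrm{O}(N)$.

All these eigenvalues lie in $(0,2)$. So for $0<T<2\pi$, the fixed space of
$R^B_T$ is the eigenspace for the eigenvalue $2\pi/T>1$. This space is null for
$t_0$, and it meets $L$ in a sphere of dimension $2m-1$, where $m$ is its complex
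dimension. The list in (c) therefore consists of the numbers $2\pi/(1+\beta_j)$
with $\beta_j>0$. It is invariant under topological conjugacy, and it determines
$F_B$ up to isometry. This proves Theorem~\ref{invariant}.

Let $T^r\subset\mathrm{SO}(N)$ be a maximal torus containing $e^{\R B}$. The group
$\mathrm{U}(1)\times T^r$ acts on $L$ and commutes with the flow. Its $2r$ null
weight lines meet $L$ in closed orbits. If there are only finitely many closed
orbits, then each is invariant under this connected group. Each is then the circle
in a $T^r$-invariant null line, so there are no others.
\end{proof}

\section{Holomorphic discs and the proof of Theorem~\ref{discs}}\label{sec:discs}

Let $F$ be a metric of flag curvature~$1$ on $M=S^n$. Proposition~\ref{normal}
gives a matrix $B$ and embeds $M\subset W$ in the quadric. By \eqref{fv}, the
$f_v$ are discs with $\gamma_{f_v}=\gamma_v$. So every metric comes from an
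admissible pair. The pair $(B,S^n)$ is admissible with the metric $F_B$, since the
geodesic $e^{sB}(x\cos s+y\sin s)$ belongs to the disc
$\frac12\bigl((x+iy)+\lambda(x-iy)\bigr)$.

\begin{lemma}\label{unique}
Let $(B,P)$ be admissible with metric $F$, and let $Z$ be the cone of $(P,F)$.
Then the identity of $P$ extends to a biholomorphism
$\Psi\colon Z\to\C^N\setminus\{0\}$ that takes $t$ to $t_0$ and $R$ to~$R^B$.
Moreover, $F$ is determined by $(B,P)$.
\end{lemma}

\begin{proof}
Let $\hat f_v$ be the disc with boundary values $R^B_s\gamma_v(s)$. It depends
smoothly on $v$ by Cauchy's formula, and
$\hat f_{\varphi_sv}(\lambda)=R^B_{-s}\hat f_v(e^{2is}\lambda)$. So
$\Psi[v,\lambda,\eta]=R^B_\eta\hat f_v(\lambda)$ is well defined on~$\cU$. The
derivative $D_j(\lambda)\hat f_v(\lambda)$ is holomorphic in $\lambda$, and it
vanishes on the unit circle by~\eqref{jacobi}. Hence it vanishes identically, and
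$\Psi$ is holomorphic on~$\cU$. It extends continuously, and so holomorphically, to
$Z$, with $\Psi|_P=\Id$.

Identify $Z$ with $\C^N\setminus\{0\}$ by Proposition~\ref{normal}. By Hartogs'
theorem, $\Psi$ is an entire map. It intertwines two contracting linear actions, so
it is polynomial and fixes the origin. It preserves $t_0$, so $d\Psi(0)$ is
invertible. By equivariance, $\Psi$ is then a polynomial automorphism.

The continuous function $h$ is plurisubharmonic on~$Z$. On $\cU$ this
is~\eqref{levi}. At the remaining points it holds because $h=\tau+\frac12\log|t|$,
and $\tau\ge0$ vanishes there. Transport $h$ by $\Psi$, and let $f$ be any disc of
$(B,P)$. It avoids the origin, since $t_0\circ f=\lambda$. The subharmonic function
$h\circ f$ vanishes on the boundary, so $h\circ f\le0$. Therefore the curve
$R^B_{-i\epsilon}f(e^{-2\epsilon})$ in $W$ satisfies $\tau\le\epsilon$. Its initial
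velocity is $J\dot\gamma_f(0)$, so $F(\dot\gamma_f(0))\le1$ by Lemma~\ref{tube}. If
$F'$ is another metric that makes $(B,P)$ admissible, this gives $F\le F'$. By
symmetry $F=F'$.
\end{proof}

An isometry induces an isomorphism of cones. So by Lemma~\ref{unique}, admissible
pairs with isometric metrics are equivalent. Conversely, an equivalence takes discs
to discs, and is an isometry by the uniqueness of~$F$. The map $d\Psi(0)$ conjugates
the matrix of Proposition~\ref{normal} to~$B$. Hence the two have the same
eigenvalues, and the geodesic flow of $F$ is conjugate to that of~$F_B$.

It remains to prove openness. As in~\cite{LeMa}, we perturb the discs. Along a disc
$f$, the linearized problem asks for holomorphic sections of $f^*\ker dt_0$ with
boundary values in $R^B_s(T_{\gamma_f(s)}P)$. In a suitable holomorphic frame, this
boundary condition is $\bigoplus_{j=1}^n\lambda^{\kappa_j/2}\R$. The integers
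$\kappa_j$ are the \textit{partial indices}. If they are nonnegative, the linearized
operator is surjective. The nearby discs then form a manifold of dimension
$\sum(\kappa_j+1)$, which varies smoothly with the boundary
condition~\cite{Globevnik,Oh}. Partial indices that differ from one another by at
most $1$ are stable under perturbation~\cite{GK}.

Let $(B,P)$ be admissible, and identify $Z$ with $\C^N\setminus\{0\}$ by~$\Psi$.
Differentiating $f_v$ with respect to $v$ gives holomorphic sections $\xi f_v$ and
$e_j^{\rm h}f_v-i\,e_j^{\rm v}f_v$ of $f_v^*\ker dt_0$. Their boundary values are
$R_s\dot\gamma_v(s)$ and $e^{-is}R_se_j(s)$, with $e_j(s)$ parallel. In the interior,
$(\theta_0,\theta_1)$ takes the values $(-1,0)$ and $(0,2e_j)$ on them. So they form
a frame, and the partial indices are $(0,1,\dots,1)$. The family
$\{f_v\}\cong\Sigma$ has dimension $2n-1$, and is thus a compact regular component
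of the space of discs.

Let $(B',P')$ be a nearby pair. Its boundary condition $\bigcup_sR^{B'}_sP'$ is close
to that of $(B,P)$. So our component persists as a nearby component $\Sigma'$, with
the same partial indices. The map $\Sigma'\to TP'$, $f\mapsto\dot\gamma_f(0)$, is
close to the inclusion of $\Sigma$. It therefore identifies $\Sigma'$ with the unit
bundle of a Finsler metric $F'$ on~$P'$. The flow
$f(\lambda)\mapsto R^{B'}_{-s}f(e^{2is}\lambda)$ preserves $\Sigma'$ and shifts the
parameter of~$\gamma_f$.

Because of the partial indices, the variation fields of $\gamma=\gamma_f$ within
$\Sigma'$ are exactly the fields
$$
Y(s)=c\,E_0(s)+\sum_{j=1}^{n-1}(a^j\cos s+b^j\sin s)E_j(s),
$$
where $E_0,\dots,E_{n-1}$ is a frame of $TP'$ along $\gamma$ and $c,a^j,b^j\in\R$.
The tangent space of the indicatrix at $\dot\gamma(s)$ consists of the derivatives at
$s$ of the fields with $Y(s)=0$. So it is spanned by $E_1(s),\dots,E_{n-1}(s)$. The
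variation field $\dot\gamma$ is transverse to it, and we may take $E_0=\dot\gamma$.

The Hilbert form of $F'$ then has the value $c$ on $Y$, for every~$s$. So our flow
preserves the Hilbert form, which equals $1$ on its generator. It is therefore the
Reeb flow, and the $\gamma_f$ are the unit speed geodesics of~$F'$. Finally, for
$j\ge1$, both $E_j\cos s$ and $E_j\sin s$ are Jacobi fields. The Jacobi equation then
shows that $E_j$ is parallel and is fixed by the curvature operator. Thus $F'$ has
flag curvature~$1$, and $(B',P')$ is admissible. This completes the proof of
Theorem~\ref{discs}.

\begin{remark}\label{many}
Let $X$ be a sufficiently $C^\infty$-small vector field on $S^n$ that is invariant
under $-e^{\pi B}$. Then $P=\{\sqrt{1+|X(x)|^2}\,x+iX(x)\mid x\in S^n\}$ gives an
admissible pair $(B,P)$. These fields form a neighborhood of zero in an
infinite-dimensional space, while the polynomial automorphisms that commute with
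$R^B$ form a finite-dimensional group. So for every $n\ge2$ and every $B$, the metrics
of flag curvature~$1$ whose geodesic flow is conjugate to that of $F_B$ depend, up to
isometry, on infinitely many parameters.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{AGV} D.~Abramovich, T.~Graber, A.~Vistoli, \textit{Gromov--Witten theory of
Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem{AV} D.~Abramovich, A.~Vistoli, \textit{Compactifying the space of stable
maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem{AZ} H.~Akbar-Zadeh, \textit{Sur les espaces de Finsler \`a courbures
sectionnelles constantes}, Acad. Roy. Belg. Bull. Cl. Sci. 74 (1988).

\bibitem{Anosov} D.~V.~Anosov, \textit{Geodesics in Finsler geometry}, Proc. ICM
(Vancouver, 1974), vol.~2.

\bibitem{AB} M.~F.~Atiyah, R.~Bott, \textit{A Lefschetz fixed point formula for
elliptic complexes II}, Ann. of Math. 88 (1968).

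\bibitem{Baily} W.~L.~Baily, \textit{On the imbedding of $V$-manifolds in projective
space}, Amer. J. Math. 79 (1957).

\bibitem{BRS} D.~Bao, C.~Robles, Z.~Shen, \textit{Zermelo navigation on Riemannian
manifolds}, J. Differential Geom. 66 (2004).

\bibitem{Bryant} R.~L.~Bryant, \textit{Some remarks on Finsler manifolds with constant
flag curvature}, Houston J. Math. 28 (2002).

\bibitem{BFIMZ} R.~L.~Bryant, P.~Foulon, S.~Ivanov, V.~S.~Matveev, W.~Ziller,
\textit{Geodesic behavior for Finsler metrics of constant positive flag curvature
on~$S^2$}, J. Differential Geom. 117 (2021); arXiv:1710.03736.

\bibitem{CR} W.~Chen, Y.~Ruan, \textit{Orbifold Gromov--Witten theory}, Contemp. Math.
310 (2002).

\bibitem{vC} C.~van Coevering, \textit{Examples of asymptotically conical Ricci-flat
K\"ahler manifolds}, Math. Z. 267 (2011).

\bibitem{DK} T.~Duchamp, M.~Kalka, \textit{Singular Monge--Amp\`ere foliations}, Math.
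Ann. 325 (2003).

\bibitem{GS} E.~Gathercole, B.~Simeonov, \textit{On the symplectic cohomology of
orbifold divisor complements}, arXiv:2611.14449.

\bibitem{Globevnik} J.~Globevnik, \textit{Perturbation by analytic discs along maximal
real submanifolds of $\C^N$}, Math. Z. 217 (1994).

\bibitem{GK} I.~C.~Gohberg, M.~G.~Krein, \textit{Systems of integral equations on a
half line with kernels depending on the difference of arguments}, Amer. Math. Soc.
Transl. (2) 14 (1960).

\bibitem{GuSt} V.~Guillemin, M.~Stenzel, \textit{Grauert tubes and the homogeneous
Monge--Amp\`ere equation}, J. Differential Geom. 34 (1991).

\bibitem{Katok} A.~B.~Katok, \textit{Ergodic perturbations of degenerate integrable
Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem{Kawasaki} T.~Kawasaki, \textit{The Riemann--Roch theorem for complex
$V$-manifolds}, Osaka J. Math. 16 (1979).

\bibitem{KO} S.~Kobayashi, T.~Ochiai, \textit{Characterizations of complex projective
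spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).

\bibitem{Landi} A.~Landi, \textit{Minimal log discrepancies are lower semicontinuous
and bounded}, arXiv:2611.30971.

\bibitem{LaMe} C.~Lange, T.~Mettler, \textit{Deformations of the Veronese embedding and
Finsler $2$-spheres of constant curvature}, arXiv:1812.00827.

\bibitem{LeMa} C.~LeBrun, L.~J.~Mason, \textit{Zoll manifolds and complex surfaces},
J. Differential Geom. 61 (2002).

\bibitem{LS} L.~Lempert, R.~Sz\H{o}ke, \textit{Global solutions of the homogeneous
complex Monge--Amp\`ere equation and complex structures on the tangent bundle of
Riemannian manifolds}, Math. Ann. 290 (1991).

\bibitem{LZ} C.~Li, Z.~Zhou, \textit{Minimal log discrepancy and orbifold curves},
arXiv:2502.11847.

\bibitem{Milnor} J.~Milnor, \textit{Singular points of complex hypersurfaces}, Ann. of
Math. Studies 61, 1968.

\bibitem{Oh} Y.-G.~Oh, \textit{Riemann--Hilbert problem and application to the
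perturbation theory of analytic discs}, Kyungpook Math. J. 35 (1995).

\bibitem{Shen} Z.~Shen, \textit{Finsler manifolds of constant positive curvature},
Contemp. Math. 196 (1996).

\bibitem{Xu} M.~Xu, \textit{Finsler spheres with constant flag curvature and finite
orbits of prime closed geodesics}, Pacific J. Math. 302 (2019).

\bibitem{Ziller} W.~Ziller, \textit{Geometry of the Katok examples}, Ergodic Theory
Dynam. Systems 3 (1983).

\end{thebibliography}

\end{document}
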